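\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bE{\mathbb{E}}
\def\bP{\mathbb{P}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cZ{\mathcal{Z}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}
\title[Non-uniqueness at the borderline of the Schauder theory]{Non-uniqueness at the borderline of the Schauder theory for non-local and second-order equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{60H10, 35R09, 35A02, 60G52}
\keywords{non-local equations, Schauder estimates, martingale problem, weak uniqueness, critical drift.}

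\begin{abstract}
We construct a uniformly elliptic stochastic differential equation in the plane, with time-dependent coefficients, for which uniqueness in law fails. The coefficients are smooth outside a set of times of arbitrarily small dimension. The noise may be a Brownian motion or a stable process of any order $\sigma$. For non-local operators of order $\sigma\le 1$ we also show that uniqueness fails for drifts in $C^{1-\sigma}$ ($L_\infty$ if $\sigma=1$), the borderline class of the Schauder theory. In the opposite direction, we prove that the one-dimensional equation with Cauchy noise is well posed for every bounded time-independent drift.
\end{abstract}

\maketitle

\section{Introduction and Main results}

This paper studies uniqueness for operators whose coefficients lie just outside the range of the Schauder theory. Let $a^{ij}(t,x)D_{ij}$ be a second-order operator in $\bR^d$ with bounded, uniformly elliptic coefficients. If the coefficients are H\"older continuous in $x$, uniformly in $t$, then the Schauder estimates imply that the associated diffusion is unique in law. Uniform continuity in $x$ is enough \cite{SV}, and so is vanishing mean oscillation in $x$ \cite{Kr07}.

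For measurable coefficients the answer depends on the dimension. Uniqueness holds when $d=1$. It also holds when $d=2$, provided that the matrix $(a^{ij})$ is independent of $t$ or has constant trace; see \cite{Kr69} and \cite[Sect. 7.3]{SV}. Nadirashvili \cite{Na} showed that it fails when $d\ge 3$; see also Safonov \cite{Sa}. To our knowledge, the remaining case of time-dependent coefficients in the plane has been open. We refer to \cite{Kr04} for further classes in which uniqueness is known.

The same question arises for the non-local operators of order $\sigma\in(0,2)$,
\begin{equation}\label{eqL}
Lu(x)=\int_{\bR^d}\big(u(x+y)-u(x)-y\cdot\nabla u(x)\chi^{(\sigma)}(y)\big)K(t,x,y)\,dy .
\end{equation}
Here $\chi^{(\sigma)}$ equals $0$, $1_{B_1}$, or $1$ according as $\sigma<1$, $\sigma=1$, or $\sigma>1$, and
\begin{equation}\label{eqK}
\frac{\nu}{|y|^{d+\sigma}}\le K\le \frac{\Lambda}{|y|^{d+\sigma}},\qquad
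\int_{\partial B_r}yK\,dS(y)=0\quad\text{for all $r>0$ if $\sigma=1$}.
\end{equation}
Our starting point is the work of Dong and Kim \cite{DK}. They proved Schauder estimates and unique solvability for time-independent kernels such that $|y|^{d+\sigma}K$ is H\"older continuous in $x$, with no regularity in $y$. Related results, including the well-posedness of the martingale problem, are in \cite{AK,Ba,MP}. For recent $L_p$-estimates under weaker continuity assumptions, and for counterexamples to such estimates, see \cite{DJK,Ry}.

When $\sigma\le1$, a drift term $b\cdot\nabla u$ is not of lower order, and it leads to a second borderline. For the fractional Laplacian and many other operators, Schauder estimates hold if $b\in C^\gamma$ with $\gamma>1-\sigma$; see \cite{Si2,CMP,LZ}. Tanaka, Tsuchiya, and Watanabe \cite{TTW} showed that uniqueness can fail when $\gamma<1-\sigma$. In the scale-invariant class $C^{1-\sigma}$, solutions still satisfy a H\"older estimate, whatever the size of $b$. This is due to Silvestre \cite{Si1}, and to Caffarelli and Vasseur \cite{CV} for $\sigma=1$ and divergence-free $b$. As far as we know, uniqueness for large drifts in this class has been open, even for the Cauchy process. In that case small drifts and continuous drifts were treated in \cite{Ts,TTW}.

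We answer both questions in the negative. Our results concern equations of the form
\begin{equation}\label{sde}
dX_t=A(t,X_{t-})\,dZ_t+b(t,X_t)\,dt,
\end{equation}
where $Z$ is a L\'evy process. The laws of the weak solutions of \eqref{sde} are the solutions of the corresponding martingale problem \cite{Ku11}.

Coordinates of processes are written as superscripts. An isotropic $\sigma$-stable process is normalized by $\bE e^{i\xi\cdot Z_t}=e^{-t|\xi|^\sigma}$, so that $Z/\sqrt2$ is a Brownian motion when $\sigma=2$. For $\sigma=1$, the symbol $C^{1-\sigma}$ stands for the space of bounded Borel functions. The letter $N$ denotes constants which may change from line to line.

\begin{theorem}[Non-uniqueness in the plane]\label{thm1}
Let $\sigma\in(0,2]$, $\delta\in(0,1)$, and let $Z$ be an isotropic $\sigma$-stable process in $\bR^2$. There exist a number $\rho>0$, a compact set $\cC\subset[0,1]$ of Hausdorff dimension less than $\delta$, and Borel functions $a_1(t,x_2)$, $a_2(t,x_1)$ with values in $[\rho,1]$ such that the following hold.

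i) The function $a=(a_1,a_2)$ is smooth in $x$ for every $t$, and it is smooth in $(t,x)$ outside $\cC\times\bR^2$. Moreover,
$$
\int_0^1\|a(t,\cdot)\|_{C^\gamma}^q\,dt<\infty\quad\text{whenever }\gamma,q>0,\ \gamma q\le(1-\delta)\sigma .
$$

ii) For every initial distribution, the system
\begin{equation}\label{planar}
dX^1_t=a_1(t,X^2_{t-})^{1/\sigma}\,dZ^1_t,\qquad dX^2_t=a_2(t,X^1_{t-})^{1/\sigma}\,dZ^2_t
\end{equation}
has two weak solutions. The quantity $\bE\int_0^1a_2(t,X^1_t)\,dt$ is at least $1/2$ for one of them and at most $1/100$ for the other.
\end{theorem}

For $\sigma=2$ the generator is $a_1(t,x_2)D_{11}+a_2(t,x_1)D_{22}$, which is in divergence form and in non-divergence form at the same time. For $\sigma<2$ it is an operator \eqref{eqL} with
$$
K=c_\sigma(\det A)^{-1}|A^{-1}y|^{-2-\sigma},\qquad A=\operatorname{diag}(a_1^{1/\sigma},a_2^{1/\sigma}).
$$
This kernel satisfies \eqref{eqK}, and at each fixed time it satisfies the hypotheses of \cite{DK}. In both cases the two solutions have different time marginals. Thus the forward Kolmogorov equation has two probability solutions with the same initial datum.

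\begin{remark}
For $\sigma=2$ and $\gamma\in(0,1]$, the threshold $\gamma q=2$ in i) is sharp. If $q<\infty$ and $\gamma q\ge2$, then H\"older's inequality shows that any coefficient in $L_q(C^\gamma)$ has vanishing mean oscillation in $x$ in the sense of \cite{Kr07}. Uniqueness in law then follows from that paper.
\end{remark}

We next consider an additive noise and a critical drift:
\begin{equation}\label{drift}
dX_t=b(t,X_t)\,dt+dZ_t,\qquad X_0=x .
\end{equation}

\begin{theorem}[Non-uniqueness for critical drifts]\label{thm2}
Let $\sigma\in(0,1]$. Let $Z$ be generated by an operator \eqref{eqL} whose kernel $K=K(y)$ satisfies \eqref{eqK}. In each of the following cases there is a vector field $b$, depending only on $d,\sigma,\Lambda$, such that $\sup_t\|b(t,\cdot)\|_{C^{1-\sigma}}<\infty$ and \eqref{drift} has two weak solutions with different time marginals.

i) $d\ge2$, $b$ is independent of $t$, and $x$ is any point with $|x_2|\le1/2$.

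ii) $d=1$, and $x$ is arbitrary.

iii) $d=2$, $\operatorname{div}b=0$, and $x$ is arbitrary.
\end{theorem}

For $\sigma<1$ the drift is continuous, and we obtain a linear elliptic equation without a comparison principle.

\begin{corollary}\label{cor}
Let $\sigma\in(0,1)$, $d\ge 2$, $\lambda>0$, and $f(x)=-\arctan x_1$. Let $L$ and $b$ be as in Theorem \ref{thm2} i). Then the equation
\begin{equation}\label{ell}
Lu+b\cdot\nabla u-\lambda u=f\quad\text{in }\bR^d
\end{equation}
has a bounded viscosity subsolution $u^+$ and a bounded viscosity supersolution $u^-$ with $u^+(0)>u^-(0)$. If $L=-(-\Delta)^{\sigma/2}$, then \eqref{ell} has two different bounded, uniformly continuous viscosity solutions.
\end{corollary}

The only case not covered by Theorem \ref{thm2} is that of a time-independent drift on the line. For the Cauchy process this case is a true exception.

\begin{theorem}[Well-posedness on the line]\label{thm3}
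Let $Z$ be the symmetric Cauchy process in $\bR$ and $b=b(x)$ be a bounded Borel function. Then for every $x$ the equation \eqref{drift} has a strong solution, which is unique pathwise and in law.
\end{theorem}

We do not know whether an analogous statement holds for $\sigma<1$ and $b\in C^{1-\sigma}(\bR)$.

The counterexamples share one mechanism. The coefficients act only in the gaps of a self-similar Cantor set of times. We allow the equation to be modified on the $n$-th generation of this set, whose measure tends to zero. We then show by induction on $n$ that such a modification can decide the behavior of the process at unit scale.

In Theorem \ref{thm1} the induction rests on the fact that a particle spends most of its time where it is slow. By choosing the speed of $X^1$ on many short intervals, we choose the position of $X^1$ modulo a small period. This position determines the speed of $X^2$ on a long interval. In the next generation the two coordinates exchange roles.

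\begin{remark}
The examples in \cite{Na,Sa} also use infinitely many scales. Flows which alternate directions on shrinking time intervals go back to Aizenman \cite{Ai} and Depauw \cite{De}. The recursion in Lemma \ref{lemgood}, which tolerates one error per step, is in the spirit of von Neumann \cite{vN}. The proof of Theorem \ref{thm3} uses an analytic function with prescribed argument, as in \cite{HS}, together with a variant of the theorem in \cite{NN} on positive functions in $H^{1/2}$.
\end{remark}

Section \ref{sec2} contains two standard lemmas. Theorem \ref{thm1} is proved in Section \ref{sec3}, Theorem \ref{thm2} and Corollary \ref{cor} in Section \ref{sec4}, and Theorem \ref{thm3} in Section \ref{sec5}.

\section{Auxiliary results}\label{sec2}

All filtrations satisfy the usual conditions. A L\'evy process relative to $(\cF_t)$ is adapted, and its increments after time $t$ are independent of $\cF_t$.

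\begin{lemma}\label{lemlim}
Let $A$ and $b$ be bounded Borel functions and
$$
X^{(n)}_t=\xi+\int_0^tA^{(n)}_s\,dZ_s+\int_0^tb^{(n)}_s\,ds,
$$
where $A^{(n)}$ and $b^{(n)}$ are predictable and uniformly bounded. Suppose that for every $T$,
\begin{equation}\label{approx}
\bE\int_0^T\Big(\big|A^{(n)}_t-A(t,X^{(n)}_t)\big|+\big|b^{(n)}_t-b(t,X^{(n)}_t)\big|\Big)\,dt\to0 .
\end{equation}
Then a subsequence of $X^{(n)}$ converges in law, in the Skorokhod space, to a process $X$ with no fixed times of discontinuity. If, for almost every $t$, the functions $A(t,\cdot)$ and $b(t,\cdot)$ are almost surely continuous at $X_t$, then $X$ is a weak solution of \eqref{sde}.
\end{lemma}

\begin{proof}
Split $Z$ into large jumps, a square integrable martingale, and a drift. This shows that the oscillation of $X^{(n)}$ on $[\tau,\tau+\eta]$ tends to zero in probability as $\eta\to0$, uniformly in $n$ and in the stopping time $\tau$. It also shows that $\sup_{t\le T}|X^{(n)}_t|$ is bounded in probability. The first assertion follows from Aldous's criterion \cite[Chap. VI]{JS}.

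Let $f\in C_0^\infty$. By It\^o's formula,
$$
f(X^{(n)}_t)-\int_0^tH\big(X^{(n)}_s,A^{(n)}_s,b^{(n)}_s\big)\,ds
$$
is a martingale. Here $H$ is a function which is bounded and uniformly continuous when its last two arguments stay bounded. By \eqref{approx}, we may replace $A^{(n)}_s,b^{(n)}_s$ by $A(s,X^{(n)}_s),b(s,X^{(n)}_s)$, with an error which tends to zero in $L_1$. The resulting functional of the path is bounded, and it is almost surely continuous under the law of $X$. Hence $X$ solves the martingale problem.
\end{proof}

Denote by $\cZ(\kappa)$ the class of L\'evy processes such that
\begin{equation}\label{max}
\bP\Big(\sup_{s\le t}|Z_s|>r\Big)\le\kappa\, t\,r^{-\sigma}\quad\text{for all }t,r>0 .
\end{equation}
If $Z\in\cZ(\kappa)$ and $M$ is a matrix of norm at most $\rho^{-1/\sigma}$, then the process $M(Z_{c+\rho t}-Z_c)$ again belongs to $\cZ(\kappa)$.

\begin{lemma}\label{lemmax}
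The process $Z$ in Theorem \ref{thm2} belongs to $\cZ(N\Lambda)$, where $N=N(d,\sigma)$. For $t>0$, the variable $Z_t$ has a density.
\end{lemma}

\begin{proof}
Take a smooth $\eta$ with $0\le\eta\le1$, $\eta(0)=0$, and $\eta=1$ outside $B_1$. By \eqref{eqK}, we have $|L[\eta(\cdot/r)]|\le N\Lambda r^{-\sigma}$. Dynkin's formula, applied up to the exit time from $B_r$, gives \eqref{max}. The lower bound in \eqref{eqK} gives $|\bE e^{i\xi\cdot Z_t}|\le e^{-ct|\xi|^\sigma}$, which proves the second assertion.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec3}

Let $m\ge10$ be an integer and $0<\rho\le m^{-2}$. Set
$$
\ell=\rho^{1/\sigma},\qquad t_j=j/m,\qquad I_j=[t_j,t_j+\rho]\quad(0\le j<m),
$$
$$
\cC_0=[0,1],\qquad \cC_{n+1}=\bigcup_{j=0}^{m-1}(t_j+\rho\,\cC_n),\qquad \cC=\bigcap_n\cC_n .
$$
Then $|\cC_n|=(m\rho)^n$, and the dimension of $\cC$ is at most $\log m/\log(1/\rho)$. Fix $\zeta\in C_0^\infty((0,1)\setminus\cC_1)$ with $0\le\zeta\le1$ and $\int\zeta\,dt\ge1-2/m$.

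Let $J(x_1,x_2)=(x_2,x_1)$. For an $\bR^2$-valued function $w(t,x)$ which vanishes for $t\notin[0,1]$, define
\begin{equation}\label{defS}
\cS w(t,x)=\sum_{j=0}^{m-1}Jw\Big(\frac{t-t_j}{\rho},\frac{Jx}{\ell}\Big).
\end{equation}

We write $\bar g$ for the mean of a $1$-periodic function $g$. Fix smooth $1$-periodic functions $\phi,g_0,g_1$ with values in $[0,1]$ such that
$$
\bar\phi=\tfrac18,\quad \bar g_0=\tfrac12,\quad \bar g_1=\tfrac1{16},\qquad
\phi=0\text{ on }\{g_0\ne0\},\quad\phi=1\text{ on }\{g_1\ne0\}.
$$
Define $h>0$ by $h^\sigma=\sqrt m\,\rho$, and put
$$
w_0(t,x)=\big(0,\zeta(t)\phi(x_1/h)\big),\qquad a=(\rho,\rho)+(1-\rho)\sum_{k=0}^\infty\cS^kw_0 .
$$
The $k$-th term vanishes unless $t\in\cC_k\setminus\cC_{k+1}$. Therefore $a$ takes values in $[\rho,1]^2$ and has the smoothness stated in the theorem. The component $a_1$ depends only on $(t,x_2)$, and $a_2$ depends only on $(t,x_1)$. Furthermore,
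\begin{align}
a(t_j+\rho s,x)&=Ja(s,Jx/\ell),&&s\in[0,1],\label{self}\\
a(t,x)&=\big(\rho,\ \rho+(1-\rho)\zeta(t)\phi(x_1/h)\big),&&t\notin\cC_1.\label{gap}
\end{align}

By an \emph{$n$-approximation} starting from $\xi$ we mean a process
$$
X^i_t=\xi^i+\int_0^t(\alpha^i_s)^{1/\sigma}\,dZ^i_s,\qquad i=1,2,\quad t\in[0,1],
$$
where $\alpha$ is predictable, takes values in $[\rho,1]^2$, and satisfies $\alpha_t=a(t,X_{t-})$ for $t\notin\cC_n$. The next proposition is the main step.

\begin{proposition}\label{prop}
There is an $m=m(\sigma)$ such that the following holds for all $\rho\in(0,m^{-2}]$ and $n\ge0$. Let $Z$ be an isotropic $\sigma$-stable process relative to $(\cF_t)$, let $\xi$ be $\cF_0$-measurable, and let $\Gamma\in\cF_0$. Then there is an $n$-approximation starting from $\xi$ such that $v:=\bE\big[\int_0^1\alpha^2_t\,dt\,\big|\,\cF_0\big]$ satisfies
\begin{equation}\label{hilo}
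v\ge\tfrac12\quad\text{on }\Gamma,\qquad v\le\tfrac1{100}\quad\text{on }\Gamma^c .
\end{equation}
\end{proposition}

\begin{proof}
For $n=0$ take $\alpha=(1,1)$ on $\Gamma$ and $\alpha=(\rho,\rho)$ on $\Gamma^c$. Assume that the statement holds for $n$. Below, the constants $N$ depend only on $\sigma$. In particular, they are independent of $m$, $\rho$, and $n$.

\emph{Step 1: Construction.} We write $Y_t=X^1_t/h$ and $Y_j=Y_{t_j}$. Suppose that $X$ has been constructed up to time $t_j$. Let
$$
\Gamma_j=\big(\Gamma\cap\{\phi(Y_j)<1\}\big)\cup\big(\Gamma^c\cap\{\phi(Y_j)>0\}\big).
$$
We apply the induction hypothesis with the filtration $(\cF_{t_j+\rho s})_{s\ge0}$, the event $\Gamma_j$, the initial point $\ell^{-1}JX_{t_j}$, and the isotropic stable process $\ell^{-1}J(Z_{t_j+\rho s}-Z_{t_j})$. If $(\tilde X,\tilde\alpha)$ is the resulting $n$-approximation, we set
$$
X_{t_j+\rho s}=\ell J\tilde X_s,\qquad \alpha_{t_j+\rho s}=J\tilde\alpha_s,\qquad s\in(0,1].
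$$
On $(t_j+\rho,t_{j+1}]$ we solve \eqref{planar}. By \eqref{gap}, this system is triangular there and is solved by two successive integrations.

In view of \eqref{self}, this procedure yields an $(n+1)$-approximation. The variables
$$
v_j=\rho^{-1}\,\bE\Big[\int_{I_j}\alpha^1_t\,dt\,\Big|\,\cF_{t_j}\Big]\in[0,1]
$$
satisfy
\begin{equation}\label{vj}
v_j\ge\tfrac12\quad\text{on }\Gamma_j,\qquad v_j\le\tfrac1{100}\quad\text{on }\Gamma_j^c .
\end{equation}

\emph{Step 2: Two averaged estimates.} Denote $\bE_0=\bE[\,\cdot\,|\cF_0]$ and $\langle U_j\rangle=m^{-1}\sum_{j=0}^{m-1}\bE_0U_j$. For a smooth periodic function $\psi$, the process
\begin{equation}\label{mart}
\psi(Y_t)+h^{-\sigma}\int_0^t\alpha^1_s\,\big((-\Delta)^{\sigma/2}\psi\big)(Y_s)\,ds
\end{equation}
is a martingale. Since $\alpha^1=\rho$ outside the intervals $I_j$, we have
$$
h^{-\sigma}\int_{t_j}^{t_{j+1}}\alpha^1_s\,ds\le2\rho h^{-\sigma}=2m^{-1/2}.
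$$
Let $g$ be one of $\phi,g_0,g_1$. We use \eqref{mart} with $\psi=g$ and $\psi=g^2$, and expand the square. This gives $\bE\big[|g(Y_t)-g(Y_j)|^2\,\big|\,\cF_{t_j}\big]\le Nm^{-1/2}$ for $t\in[t_j,t_{j+1}]$. Hence
\begin{equation}\label{osc}
\bE_0|g(Y_t)-g(Y_j)|\le Nm^{-1/4},\qquad t\in[t_j,t_{j+1}].
\end{equation}

Now let $\psi$ be the smooth periodic solution of $(-\Delta)^{\sigma/2}\psi=g-\bar g$ with mean zero. By \eqref{mart},
$$
\frac1{m\rho}\Big|\bE_0\int_0^1\alpha^1_t\,\big(g(Y_t)-\bar g\big)\,dt\Big|\le\frac{2h^\sigma\sup|\psi|}{m\rho}\le Nm^{-1/2}.
$$
The times outside $\bigcup_jI_j$ contribute at most $1/m$ to the left-hand side. On $I_j$ we use \eqref{osc} to replace $g(Y_t)$ by $g(Y_j)$. We obtain
\begin{equation}\label{flux}
\big|\langle v_j\,g(Y_j)\rangle-\bar g\,\langle v_j\rangle\big|\le\varepsilon,\qquad \varepsilon:=Nm^{-1/4}.
\end{equation}

By \eqref{gap}, and since $\zeta=0$ on $\cC_1$, we have $|\alpha^2_t-\phi(Y_{t-})|\le\rho+1-\zeta(t)$ for all $t\in(0,1]$. Using \eqref{osc} again, and increasing $N$ in the definition of $\varepsilon$, we get
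\begin{equation}\label{out}
\big|v-\langle\phi(Y_j)\rangle\big|\le\varepsilon .
\end{equation}
We fix $m$ so large that $\varepsilon\le10^{-3}$.

\emph{Step 3: Conclusion.} On $\Gamma$, \eqref{vj} gives $v_jg_1(Y_j)\le1/100$ and $1-\phi(Y_j)\le2v_j$. By \eqref{flux} with $g=g_1$, we have $\langle v_j\rangle\le16/100+16\varepsilon$. Therefore, by \eqref{out},
$$
v\ge1-2\langle v_j\rangle-\varepsilon\ge\tfrac{68}{100}-33\varepsilon\ge\tfrac12 .
$$

On $\Gamma^c$, \eqref{vj} gives $v_jg_0(Y_j)\le1/100$ and $\phi(Y_j)\le2v_j\phi(Y_j)$. By \eqref{flux} with $g=g_0$, we have $\langle v_j\rangle\le1/50+2\varepsilon$. By \eqref{out} and \eqref{flux} with $g=\phi$,
$$
v\le2\langle v_j\phi(Y_j)\rangle+\varepsilon\le\tfrac14\langle v_j\rangle+3\varepsilon\le\tfrac1{200}+4\varepsilon\le\tfrac1{100}.
$$
This proves \eqref{hilo} for $n+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $m$ from Proposition \ref{prop}, and then choose $\rho\le m^{-2}$ with $m\rho^\delta<1$. The dimension of $\cC$ is then less than $\delta$. For $t\in\cC_k\setminus\cC_{k+1}$ we have $\|a(t,\cdot)\|_{C^\gamma}\le N\ell^{-k\gamma}$, with $N$ independent of $k$. If $\gamma q\le(1-\delta)\sigma$, it follows that
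$$
\int_0^1\|a(t,\cdot)\|^q_{C^\gamma}\,dt\le N\sum_{k=0}^\infty\big(m\rho^{1-\gamma q/\sigma}\big)^k\le N\sum_{k=0}^\infty(m\rho^\delta)^k<\infty .
$$
This proves i).

Let $\xi$ have the given initial distribution. For each $n$ apply Proposition \ref{prop} with $\Gamma$ equal to the whole probability space, and continue the approximation with $\alpha=a=(\rho,\rho)$ after time $1$. Since $|\cC_n|\to0$ and $a$ is continuous in $x$ for every $t$, Lemma \ref{lemlim} gives a weak solution of \eqref{planar}.

The functional $\int_0^1a_2(t,X^1_t)\,dt$ is bounded and continuous on the Skorokhod space. For an $n$-approximation it differs from $\int_0^1\alpha^2_t\,dt$ by at most $|\cC_n|$. Hence its expectation for the limit is at least $1/2$. The choice $\Gamma=\emptyset$ gives in the same way a solution for which this expectation is at most $1/100$.
\end{proof}

\section{Proofs of Theorem \ref{thm2} and Corollary \ref{cor}}\label{sec4}

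In this section $\sigma\in(0,1]$. If $X$ solves \eqref{drift} with the noise $\theta Z$, then $X/\theta$ solves it with the noise $Z$ and the drift $\theta^{-1}b(t,\theta x)$. We choose $\theta\le1$ small and use Lemma \ref{lemmax}. It is then enough to treat $Z\in\cZ(\kappa_0)$, where $\kappa_0=\kappa_0(\sigma)$ is as small as we wish.

For parts i) and ii) we construct a planar field $(\beta(x),1)$, so that the second coordinate serves as a clock. Set
$$
\rho=\tfrac1{550},\qquad\ell=\rho^{1/\sigma}\le\rho,\qquad\varepsilon=\tfrac{\ell}{10},\qquad p=10^{-4},
$$
and assume that $22\kappa_0\varepsilon^{-\sigma}\le p/2$. Fix $\vartheta\in C_0^\infty((5/2,11/2))$ with $0\le\vartheta\le1$ and $\vartheta=1$ on $[3,5]$. Fix a smooth odd function $g$ with
$$
|g|\le1,\qquad g(y+1)=-g(y),\qquad g=1\quad\text{on }[\varepsilon,1-\varepsilon].
$$
Let $c_{kj}=5k+1+22\rho j$ for $0\le k\le3$ and $0\le j\le24$. For each $k$, the $25$ intervals $[c_{kj},c_{kj}+22\rho]$ fill $[5k+1,5k+2]$.

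A \emph{block} is a smooth function $\beta$ on $\bR^2$, with bounded derivatives, such that $|\beta|\le1$ and $\beta=0$ for $x_2\notin[1,21]$. If $\beta$ is a block, then so is
\begin{equation}\label{defT}
\cT\beta(x)=\sum_{k=0}^3(-1)^k\vartheta(x_2-5k)g(x_1)+\frac\ell\rho\sum_{k,j}\beta\Big(\frac{x_1}\ell,\frac{x_2-c_{kj}}\rho\Big),
\end{equation}
because the terms are supported in disjoint strips.

Given a block $\beta$, a planar $Z\in\cZ(\kappa_0)$, and a point $x$ with $|x_2|\le1/2$, let $X$ be the unique solution of \eqref{drift} with $b=(\beta,1)$. We say that $X$ \emph{succeeds} if
$$
\sup_{t\le22}|Z_t|\le\varepsilon\qquad\text{and}\qquad X^1_{22}\ge x_1+1 .
$$
The block is \emph{good} if this has probability at least $1-p$ for all such $Z$ and $x$.

\begin{lemma}\label{lemgood}
The block $\vartheta(x_2)$ is good. If $\beta$ is good, then $\cT\beta$ is good.
\end{lemma}

\begin{proof}
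Let $\Omega_0=\{\sup_{t\le22}|Z_t|\le\varepsilon\}$. By \eqref{max}, $\bP(\Omega_0^c)\le p/2$. We shift time so that $X$ runs over the interval $[x_2,x_2+22]$. On $\Omega_0$ we then have $|X^2_t-t|\le\varepsilon$, and all increments of $Z$ are at most $2\varepsilon$. For the block $\vartheta(x_2)$, the displacement of $X^1$ on $\Omega_0$ is at least $2-3\varepsilon$. This proves the first assertion.

Now let $X$ correspond to $\cT\beta$, and put $S=\operatorname{diag}(\ell,\rho)$. For $c=c_{kj}$, let $\tilde X$ be the solution for the block $\beta$ with the initial point $S^{-1}(X_c-(0,c))$ and the noise $S^{-1}(Z_{c+\rho s}-Z_c)$. This noise belongs to $\cZ(\kappa_0)$. Let $B_c$ be the event that $|X^2_c-c|\le\rho/2$ and $\tilde X$ does not succeed. Then $B_c\in\cF_{c+22\rho}$ and $\bP(B_c\,|\,\cF_c)\le p$. There are $100$ such events. The probability that two of them occur is therefore at most $\binom{100}2p^2\le p/2$. It remains to show that $X$ succeeds on $\Omega_0$ whenever at most one $B_c$ occurs.

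In the strip $c-\rho\le x_2\le c+23\rho$, only the term with $c_{kj}=c$ is present in \eqref{defT}. On $\Omega_0\setminus B_c$ the solution $\tilde X$ succeeds, so its second coordinate stays in $[-1,23]$. By uniqueness, $X_{c+\rho s}=(0,c)+S\tilde X_s$ for $s\le22$. Thus $X^1$ gains at least $\ell$ during $[c,c+22\rho]$. On $\Omega_0\cap B_c$, the drift of $X^1$ during this interval is bounded by $\ell/\rho$, so $X^1$ loses at most $22\ell+2\varepsilon$. Consequently,
\begin{equation}\label{gain}
X^1_{5k+2}-X^1_{5k+1}\ge24\ell-22\ell-2\varepsilon=18\varepsilon,\qquad 0\le k\le3 .
\end{equation}

Let $n_0$ be the even integer with $n_0\le x_1<n_0+2$. We claim that
\begin{equation}\label{round}
X^1_{5k+1}\ge n_0+k-5\varepsilon,\qquad0\le k\le4 .
\end{equation}
This holds for $k=0$, since $X^1$ has no drift before time $1$. Assume it for some $k\le3$. For $t\in[5k+2,5k+6]$ the drift of $X^1$ equals $\vartheta(X^2_t-5k)\,g(X^1_t-n_0-k)$. Consider the Lipschitz function
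$$
y(t)=X^1_t-n_0-k-(Z^1_t-Z^1_{5k+2}).
$$
By \eqref{gain}, $y(5k+2)\ge13\varepsilon$. Whenever $3\varepsilon\le y\le1-3\varepsilon$, we have $y'=\vartheta(X^2_t-5k)\ge0$. The integral of this last function over $[5k+2,5k+6]$ is at least $2-2\varepsilon$. Hence $y(5k+6)\ge1-3\varepsilon$, which gives \eqref{round} for $k+1$.

After time $21$ the coordinate $X^1$ has no drift. Its final value is therefore at least $n_0+4-7\varepsilon\ge x_1+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} i) and ii)]
Let $\beta_n^\pm=\cT^n(\pm\vartheta(x_2))$. By Lemma \ref{lemgood}, each $\beta_n^+$ is good. Since $g$ is odd, $\beta_n^-(x_1,x_2)=-\beta_n^+(-x_1,x_2)$. The corresponding solutions $X^{n,\pm}$ therefore satisfy
\begin{equation}\label{sep}
\bP\big(\pm(X^{n,\pm,1}_{22}-x_1)\ge1\big)\ge1-p .
\end{equation}

Set $F_0=[0,22]$, $F_{n+1}=\bigcup_{k,j}(c_{kj}+\rho F_n)$, and $F=\bigcap_nF_n$. Then $|F_n|\le22(2/11)^n$. The differences $\cT^{n+1}0-\cT^n0$ are supported in the disjoint sets $\bR\times(F_n\setminus F_{n+1})$. Hence $\beta=\lim_n\cT^n0$ exists, satisfies $|\beta|\le1$, and is smooth outside $\bR\times F$. Since $\ell/\rho=\ell^{1-\sigma}$, we also have
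$$
|\beta_n^\pm-\beta|\le2\,\ell^{n(1-\sigma)}\,1_{F_n}(x_2).
$$

Each of $\beta$ and $\beta_n^\pm$ is a sum of functions with disjoint supports, of the form
$$
\ell^{k(1-\sigma)}H\big(x_1/\ell^k,(x_2-c)/\rho^k\big),\qquad H\in\{\cT0,\pm\vartheta(x_2)\}.
$$
Let $\sigma<1$. Because $\rho\ge\ell$, the $C^{1-\sigma}$ seminorm of each term is at most that of $H$. At most two terms contribute to the difference of the values at two points. Thus $\beta$ and $\beta^\p_n$, where $\p$ stands for either sign, are bounded in $C^{1-\sigma}(\bR^2)$ uniformly in $n$.

For i), take $b=(\beta(x_1,x_2),1,0,\dots,0)$. The planar results apply to the first two coordinates. If $\sigma<1$, the hypotheses of Lemma \ref{lemlim} follow from the uniform convergence $\beta_n^\pm\to\beta$. If $\sigma=1$, they follow from the fact that the second coordinate $x_2+t+Z^2_t$ does not depend on $n$ and has a density, while $F$ is a closed null set. We obtain two weak solutions. Both inequalities in \eqref{sep} pass to the limit, so the marginals at time $22$ are different.

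For ii), we argue in the same way with the planar noise $(Z,0)$ and $x_2=0$. The second coordinate is then equal to $t$, and the required drift is $b(t,x)=\beta(x,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} iii)]
We return to the notation $t_j$, $I_j$, $\cC_n$, $\zeta$, $\cS$ of Section \ref{sec3}, now with
$$
m=10^4,\qquad\rho=m^{-2},\qquad\ell=\rho^{1/\sigma},\qquad h=100\,\ell .
$$
Define
$$
b=\sum_{k=0}^\infty\ell^{k(1-\sigma)}\cS^kw_0,\qquad w_0(t,x)=\big(0,\zeta(t)\cos(2\pi x_1/h)\big).
$$
At each time at most one term is nonzero. Hence $b(t,\cdot)$ is smooth, divergence free, bounded by $1$, and bounded in $C^{1-\sigma}$ uniformly in $t$.

An $n$-approximation is now a process $X_t=\xi+\int_0^t\alpha_s\,ds+Z_t$, where $\alpha$ is predictable, $|\alpha|\le1$, and $\alpha_t=b(t,X_{t-})$ for $t\notin\cC_n$. We claim that, for all $Z\in\cZ(\kappa_0)$ and all $\xi$, $\Gamma$ as in Proposition \ref{prop}, there is an $n$-approximation such that $v=\bE_0\int_0^1\alpha_t^2\,dt$ satisfies $v\ge1/2$ on $\Gamma$ and $v\le-1/2$ on $\Gamma^c$. Given the claim, Lemma \ref{lemlim} yields two solutions with $\pm\bE\int_0^1b_2(t,X_t)\,dt\ge1/2$, as in the proof of Theorem \ref{thm1}.

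For $n=0$ take $\alpha=(0,\pm1)$. For the induction step let $Y=X^1/h$ and $Y_j=Y_{t_j}$. Call the set $\bZ$ on $\Gamma$, and the set $\bZ+1/2$ on $\Gamma^c$, the target. Let $D(y)$ be the distance from $y$ to the target, and let $\Gamma_j$ be the event that a nearest target point to $Y_j$ lies in $[Y_j,\infty)$. We construct $X$ as in Step 1 of Proposition \ref{prop}, except that now $\alpha_{t_j+\rho s}=(\ell/\rho)J\tilde\alpha_s$.

On $[t_j,t_{j+1}]$ the drift moves $Y$ by $\eta_j/100$, where $|\eta_j|\le1$. By the induction hypothesis, the conditional mean of $\eta_j$ points to a nearest target point and has size at least $1/2$. Let $\omega=\min\{1,2\sup_{t\le1}|Z_t|/h\}$. For $\kappa_0$ small, \eqref{max} gives $\bE\omega\le10^{-4}$. Since $D^2$ is $1$-Lipschitz and bounded by $1/4$,
$$
\bE_0D(Y_{j+1})^2\le\bE_0D(Y_j)^2-\tfrac1{100}\bE_0D(Y_j)+10^{-4}+\bE\omega .
$$
Summing in $j$, we get $\langle D(Y_j)\rangle\le3/100$. Moreover, $D(Y_t)\le D(Y_j)+1/100+\omega$ on $[t_j,t_{j+1}]$. Thus $\bE_0\int_0^1D(Y_t)\,dt\le1/20$.

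Finally, with the upper sign on $\Gamma$ and the lower sign on $\Gamma^c$, we have
$$
\pm\alpha^2_t\ge1-2\pi D(Y_{t-})-2\big(1-\zeta(t)\big).
$$
Therefore $\pm v\ge1-\pi/10-4/m\ge1/2$. The claim is proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $b_n^\pm$ be the smooth fields built from $\beta_n^\pm$ in the proof of Theorem \ref{thm2} i). Let $X^{n,\pm}$ be the corresponding solutions starting from $x$, and define
$$
v_n^\pm(t,x)=\bE\arctan X^{n,\pm,1}_t,\qquad u_n^\pm(x)=\int_0^\infty e^{-\lambda t}v_n^\pm(t,x)\,dt .
$$
The functions $u_n^\pm$ are continuous and uniformly bounded. By Dynkin's formula they are viscosity solutions of \eqref{ell} with $b_n^\pm$ in place of $b$.

Take $x=0$. We use the normalization $Z\in\cZ(\kappa_0)$; undoing it only changes the constant $c$ below. The map $\cT$ preserves order, so $\beta_n^+\ge\beta_n^-$. The two solutions have the same second coordinate, and the comparison theorem for scalar equations gives $X^{n,+,1}_t\ge X^{n,-,1}_t$ for all $t$.

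With probability at least $1-2p$, we have $\sup_{t\le22}|Z_t|\le\varepsilon$ and both events in \eqref{sep} occur. In that case, for $t\in[21.5,22]$, the difference $X^{n,+,1}_t-X^{n,-,1}_t$ is at least $1$, and $|X^{n,\pm,1}_t|\le23$. Hence
$$
u_n^+(0)-u_n^-(0)\ge c>0,
$$
with $c$ independent of $n$. Since $b_n^\pm\to b$ uniformly, the upper relaxed limit $u^+$ of $u_n^+$ is a subsolution of \eqref{ell}, and the lower relaxed limit $u^-$ of $u_n^-$ is a supersolution \cite{BI}. They satisfy $u^+(0)\ge u^-(0)+c$.

For the last assertion we use the main estimate of \cite{Si1}. It states that a bounded smooth solution of $v_t=b\cdot\nabla v-(-\Delta)^{\sigma/2}v$ is H\"older continuous at each time $t>0$, with exponent and norm depending only on $d,\sigma,t,\|b\|_{C^{1-\sigma}}$, and $\sup|v|$. Applied to $v_n^\pm$, it shows that the functions $u_n^\pm$ are uniformly equicontinuous. Along a subsequence they converge locally uniformly to two solutions of \eqref{ell}, which differ at the origin.
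\end{proof}

\section{Bounded drifts on the line}\label{sec5}

In this section $Z$ has the generator $-(-\Delta)^{1/2}$ on $\bR$, and $|b|\le B$ with $B\ge1$. Put $\theta=\arctan B<\pi/2$. We write $P[\,\cdot\,]$ for the Poisson integral in the upper half-plane, and we use Fatou's theorem and the Herglotz representation \cite[Chap. I]{Ga}.

For a weak solution $X$ of \eqref{drift}, define the probability measure $\mu$ and the functions $F$ and $H$ by
$$
\mu=\int_0^\infty e^{-t}\,\bP(X_t\in\cdot)\,dt,\qquad F(z)=\frac1{\pi i}\int\frac{\mu(dy)}{y-z},\qquad H(y)=\mu((y,\infty))-1_{y<x}.
$$
Then $|H|\le1$ and $\Re F=P[\mu]>0$.

Let $G$ be an analytic function without zeros in the upper half-plane such that $\arg G=P[\arctan b]$. Then $|\arg G|\le\theta$, so both $G$ and $1/G$ have positive real parts. It follows that $G$ has nontangential limits $k(1+ib)$ almost everywhere, where $k>0$ and $k/(1+y^2)\in L_1(\bR)$.

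\begin{lemma}\label{lemRH}
In the upper half-plane we have
\begin{equation}\label{RH}
\Im F+P[b\mu]=P[H]\qquad\text{and}\qquad\Im(GF)=P[kH].
\end{equation}
\end{lemma}

\begin{proof}
For $z=u+is$ with $s>0$, let
$$
f(y)=P[1_{(-\infty,y)}](z)=\frac12+\frac1\pi\arctan\frac{y-u}s .
$$
Then
$$
f'(y)=\frac1\pi\,\frac{s}{|y-z|^2},\qquad-(-\Delta)^{1/2}f(y)=\frac1\pi\,\frac{u-y}{|y-z|^2}.
$$
It\^o's formula gives
$$
\int\big(-(-\Delta)^{1/2}f+bf'\big)\,d\mu=\int f\,d\mu-f(x),
$$
which is the first identity in \eqref{RH}.

By Fatou's theorem, the boundary values of $F$ satisfy $\Im F+b\Re F=H$ almost everywhere. Therefore $\Phi=GF$ satisfies $\Im\Phi=kH$ almost everywhere on $\bR$.

The values of $\Phi$ lie in the sector $\Sigma=\{|\arg\zeta|\le\pi/2+\theta\}$. For $\zeta\in\Sigma$ we have $|\arg(1+\zeta)|\le N|\Im\zeta|$. Indeed, this is clear if $\Re\zeta\ge-1/2$, and in the rest of $\Sigma$ the quantity $|\Im\zeta|$ is bounded away from zero.

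For $\varepsilon>0$, the function $\varepsilon^{-1}\arg(1+\varepsilon\Phi)$ is bounded and harmonic. It is thus the Poisson integral of its boundary values, and these are dominated by $Nk$. Letting $\varepsilon\to0$ gives the second identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We first prove pathwise uniqueness. Let $X$ and $\tilde X$ be two solutions with the same filtration, noise, and initial point. Their difference is Lipschitz in $t$, and hence
$$
(X_t-\tilde X_t)^+=\int_0^t1_{X_s>\tilde X_s}\big(b(X_s)-b(\tilde X_s)\big)\,ds .
$$
This shows that the maximum and the minimum of $X$ and $\tilde X$ are solutions as well. So we may assume that $0\le X_t-\tilde X_t\le2Bt$.

Let $\tilde F$ and $\tilde H$ correspond to $\tilde X$. Then $w=H-\tilde H\ge0$, and
$$
\int_\bR w\,dy=\int_0^\infty e^{-t}\,\bE(X_t-\tilde X_t)\,dt\le2B,\qquad|F(is)-\tilde F(is)|\le\frac{2B}{\pi s^2}.
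$$
The function $G^{\pi/(2\theta)}$ has nonnegative real part, so $|G(is)|\le Ns^{2\theta/\pi}=o(s)$ as $s\to\infty$. By Lemma \ref{lemRH},
$$
\int_\bR\frac{s^2}{s^2+y^2}\,k(y)w(y)\,dy=\pi s\,\Im\big(G(F-\tilde F)\big)(is)\to0\quad\text{as }s\to\infty .
$$
By monotone convergence, $\int kw\,dy=0$. Hence $w=0$ almost everywhere, and $X=\tilde X$.

Next we prove weak existence. Take smooth $b_n$ with bounded derivatives such that $|b_n|\le B$ and $b_n\to b$ almost everywhere. Let $X^{(n)},\mu_n,F_n$ correspond to $b_n$. The first identity in \eqref{RH} gives $|\Im F_n|\le B\Re F_n+1$, so that $|\arg(F_n+1)|\le\theta$.

Fix $p>1$ with $p\theta<\pi/2$. The positive harmonic function $\Re(F_n+1)^p$ dominates $\cos(p\theta)\,|F_n+1|^p$. Therefore, for $\varepsilon>0$,
$$
\int_\bR\frac{P[\mu_n](y+i\varepsilon)^p}{1+y^2}\,dy\le N\,|F_n(i+i\varepsilon)+1|^p\le N .
$$
Thus the measures $\mu_n$ have densities which are bounded in $L_{p,\mathrm{loc}}$, uniformly in $n$.

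As in Lemma \ref{lemlim}, a subsequence of $X^{(n)}$ converges in law to a process $X$. The measure $\mu$ associated with $X$ obeys the same $L_{p,\mathrm{loc}}$ bound. By H\"older's inequality, for $f\in C_0^\infty$,
$$
\int|b_n-b_j|\,|f'|\,d\mu_n+\int|b-b_j|\,|f'|\,d\mu\to0\quad\text{as }n,j\to\infty .
$$
In the martingale identity for $f(X^{(n)})$ we may therefore replace $b_n$ by the continuous function $b_j$, let $n\to\infty$, and then let $j\to\infty$. This shows that $X$ is a weak solution.

Strong existence and uniqueness in law now follow from the Yamada--Watanabe theorem \cite{Ku07}. The theorem is proved.
\end{proof}

\end{document}
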